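\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\row}{row}

\title{Supercritical Tradeoffs from Counters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Göös, Maystre, Risse, and Sokolov proved that restricting monotone circuits to
polynomial depth can raise their size from quasipolynomial to exponential. We give
a short, self-contained proof. It replaces their bracket principle by the fact that
a finite set of numbers has a maximum, and their recursive adversary by one that
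adds $1$ to a counter. The resulting tradeoff is also stronger: the blow-up persists
up to depth $S^{\Omega(1)}$, where $S$ is the size of the small circuit, and $S$ may
be polynomial. The same argument covers resolution and cutting planes.
\end{abstract}

\section{Introduction}

Depth $O(N)$ suffices to compute any $N$-bit monotone function by a monotone circuit
of fanin~2. A size--depth tradeoff is \emph{supercritical} if it shows that small
circuits must nevertheless be much deeper than this. Göös, Maystre, Risse, and
Sokolov~\cite{GMRS} found a function that has monotone circuits of size
$N^{O(\log N)}$, but needs size $\exp(N^{\Omega(1)})$ in depth $N^{O(1)}$. We give a
simpler proof of their theorem, in the following more general form.

\begin{theorem}[Tradeoff for circuits]\label{thm:circuit}
Let $n\ge 2^{12}$ and $2\le k\le n$. Some monotone function $f$ on at most $n^{24}$
bits satisfies:
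\begin{enumerate}[label=(\roman*),noitemsep]
\item $f$ has a monotone circuit of size $n^{O(k)}$.
\item Monotone circuits for $f$ of depth less than $n^k-2$ have size at least $2^n$.
\end{enumerate}
\end{theorem}

To recover the theorem of~\cite{GMRS}, put $n=\lfloor N^{1/24}\rfloor$ and
$k=\lceil\log n\rceil$, and pad $f$ to $N$ inputs. The size in~(i) is then
$N^{O(\log N)}$, and the depth in~(ii) eventually exceeds every polynomial in $N$.
Moreover, for every $k$ the depth in~(ii) is a fixed power of the size in~(i). This
is the regime conjectured in~\cite{GGKS,FGI,FPR} and left open in~\cite{GMRS}.

The companion result of~\cite{GMRS} for resolution follows in the same way from our
second theorem.

\begin{theorem}[Tradeoff for proofs]\label{thm:proof}
Let $n\ge 2^{12}$ and $2\le k\le n$. Some $3$-CNF formula $F$ on at most $n^{24}$
variables satisfies:
\begin{enumerate}[label=(\roman*'),noitemsep]
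\item $F$ has a resolution refutation of size $n^{O(k)}$.
\item Resolution refutations of $F$ of depth less than $n^k-2$ have size at least $2^n$.
\end{enumerate}
\end{theorem}

\subsection{New technique: Counter tables}

Picture a table with $n$ rows. Each row holds a $k$-digit counter in base $n$ and
points to another row, whose counter it claims is larger. One of these claims is
false, since some counter is the largest. A prover who remembers just two rows can
find a false claim by following pointers for at most $n^k$ steps.

Remembering $n/2$ rows does not make the search faster. When a row is queried, an
adversary lets it point to a row that is neither remembered nor pointed at. If the
prover follows the pointer, the adversary adds $1$ to the counter. Forgotten rows are
reused, so the walk can last far longer than $n$ steps:
\[
\overset{\text{row }4}{\boxed{0\,9\,\underline{8}}}\ \longrightarrow\
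\overset{\text{row }7}{\boxed{\underline{0}\,9\,9}}\ \longrightarrow\
\overset{\text{row }2}{\boxed{1\,0\,\underline{0}}}\ \longrightarrow\
\overset{\text{row }4}{\boxed{1\,0\,\underline{1}}}\ \longrightarrow\ \cdots
\]
The largest counter grows by at most $1$ per query, so the adversary survives about
$n^k$ queries.

\paragraph{Local checks.}
To get a function with few inputs, the constraints must have size polynomial in $n$
even when $k$ grows. Each row therefore \emph{marks} the first digit in which the next
counter differs from its own, as underlined above. The comparison can then be checked
one column at a time.

\paragraph{Proof overview.}
Section~\ref{sec:tables} defines the tables and a related graph property $f$. It also
defines the \emph{clash problem}, which asks for a failed check in a table shared
between two players. A monotone circuit for $f$ is a dag-like protocol for this
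problem, and so is a refutation of $F$. Sections~\ref{sec:ub} and~\ref{sec:lb} prove
the two bounds below, and Section~\ref{sec:main} deduces the tradeoffs.

\begin{theorem}\label{thm:ub}
The function $f$ has a monotone circuit of size $n^{O(k)}$.
\end{theorem}

\begin{theorem}\label{thm:lb}
Every protocol for the clash problem has size at least $2^n$ or depth at least $n^k-2$.
\end{theorem}

The main saving is in the adversary. In~\cite{GMRS} it is a recursive procedure,
analysed by a double induction over containers, buffers, and legacies. Here all of
that is replaced by Lemma~\ref{lem:extend}. The rest of Section~\ref{sec:lb} does the
job of the lifting theorem that~\cite{GMRS} use as a black box. The proof of
Theorem~\ref{thm:circuit} thus needs no outside result and no CNF encoding.

\paragraph{Origins of the ingredients.}
Pointers along which a potential increases are the defining principle of
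\textsf{PLS}~\cite{JPY}. Pointing to an unused element is the usual way to prove width
lower bounds for ordering principles; compare~\cite{BG}. Buss and Thapen~\cite{BT}
already use digit expansions to obtain a supercritical tradeoff. What we add is the
observation that reusable rows with marked counters give a system of polynomial size
that stays hard for provers with polynomially large memory.

\subsection{Related work: Monotone circuit complexity}

Independently of~\cite{GMRS}, de Rezende, Fleming, Janett, Nordström, and
Pang~\cite{dRFJNP} obtained supercritical tradeoffs from a compressed cop--robber
game. One of their functions has circuits of polynomial size $S$, while size $S^{1.4}$
forces depth $N^{2.4}$. Another has circuits of quasipolynomial size $S$, while size
$S\exp((\log N)^{1.9})$ forces superpolynomial depth. Neither result gives an
exponential blow-up.

Sections~\ref{sec:pieces} and~\ref{sec:walk} follow the dag-like lifting method of
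Garg, Göös, Kamath, and Sokolov~\cite{GGKS}, in the sunflower version of Lovett, Meka,
Mertz, Pitassi, and Zhang~\cite{LMMPZ}. The test inputs are cliques and colourings, as
in Razborov~\cite{Raz85}; de Rezende and Vinyals~\cite{dRV} developed lifting for such
inputs. Lemma~\ref{lem:piece} is a weak form of the robust sunflower
lemmas~\cite{Ros,ALWZ}. We claim no novelty for this method. Our version is short
because we can afford polynomial losses, so that a second-moment estimate suffices.

\subsection{Related work: Proof complexity}

Supercritical tradeoffs originate in proof complexity~\cite{BBI,Raz16}. Fleming,
Pitassi, and Robere~\cite{FPR} proved one for resolution size and depth, and Buss and
Thapen~\cite{BT} gave a simple construction. In both, the depth is large compared with
the number of variables but not with the number of clauses, so no circuit tradeoff
follows.

Berkholz~\cite{Ber12,Ber14} showed that width-$k$ resolution and $k$-consistency can
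need $n^{\Omega(k)}$ rounds. Curticapean, Liu, Neuen, and Seppelt~\cite{CLNS} recently
obtained tight round lower bounds for the $k$-dimensional Weisfeiler--Leman algorithm
by making it run a counter. These bounds concern a prescribed amount of memory. An
exponential blow-up calls for a bound that survives when the memory grows from $O(k)$
to $n^{\Omega(1)}$.

\section{Counter Tables}\label{sec:tables}

Fix $n\ge2^{12}$ and $2\le k\le n$. Logarithms are to base $2$. Circuits have fanin
$2$ and may use constants. The size of a dag is its number of nodes, and its depth is
the number of edges on a longest path.

\subsection{Large-alphabet constraints}

A \emph{table} assigns to each \emph{cell} $(i,j)\in[n]\times[k]$ a symbol
$(s,p,d)$ from
\[
\Sigma=[n]\times[k]\times\{0,\dots,n-1\},\qquad |\Sigma|\le n^3 .
\]
We call $s$ the \emph{pointer}, $p$ the \emph{mark}, and $d$ the \emph{digit}. The
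\emph{counter} of row $i$ is the number spelled in base $n$ by the digits in cells
$(i,1),\dots,(i,k)$, most significant first. For distinct cells $(i,j)$ and $(i',j')$
holding $(s,p,d)$ and $(s',p',d')$, we impose two axioms.
\begin{enumerate}[label=(A\arabic*),leftmargin=3em,itemsep=0pt]
\item\label{a1} \emph{Rows are coherent:} If $i'=i$, then $(s',p')=(s,p)$ and $s\ne i$.
\item\label{a2} \emph{Counters increase:} If $i'=s$ and $j'=j$, then $d'=d$ when
$j<p$, and $d'>d$ when $j=p$.
\end{enumerate}
Two cells \emph{clash} if their symbols violate an axiom, with the cells taken in
either order.

\begin{lemma}\label{lem:progress}
If no two cells of row $i$ clash, then they share a pointer $s\ne i$. If in addition
none of them clashes with a cell of row $s$, then row $s$ has a larger counter than
row $i$.
\end{lemma}
\begin{proof}
By \ref{a1} and $k\ge2$, the cells share a pointer $s\neq i$ and a mark $p$. By
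\ref{a2}, the two counters agree before digit $p$, and row $s$ has the larger
$p$-th digit.
\end{proof}

\subsection{Graph encoding}

Give each cell its own set of $m=n^{10}$ vertices, and let $V$ be the set of all
$nkm\le n^{12}$ vertices. The input to $f$ is a graph $G$ on $V$, with one bit for each
pair of vertices from different cells.

A \emph{tuple in row $i$} consists of one vertex from each cell of that row. A family
$\Q$ of tuples is \emph{closed} if, for every $Q\in\Q$ and every row other than that of
$Q$, some $Q'\in\Q$ in that row makes $Q\cup Q'$ a clique of $G$. Define the monotone
function
\[
f(G)=1\iff\text{$G$ has a nonempty closed family.}
\]
This is a local consistency test for the presence of an $nk$-clique.

We test $f$ on two kinds of graphs. A \emph{transversal} $x\subseteq V$ consists of one
vertex from each cell, and $K_x$ is the graph whose edges are the pairs inside $x$. A
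\emph{colouring} is a map $y\colon V\to\Sigma$. Its graph $G_y$ joins vertices $u,v$ of
different cells unless these cells clash when they hold $y(u)$ and $y(v)$. Write $\X$
for the set of transversals and $\Y$ for the set of colourings.

\begin{lemma}\label{lem:separate}
We have $f(K_x)=1$ for all $x\in\X$, and $f(G_y)=0$ for all $y\in\Y$.
\end{lemma}
\begin{proof}
The $n$ tuples contained in $x$ form a closed family in $K_x$. Suppose $G_y$ has a
nonempty closed family. The colours of each tuple spell a counter; take a member $Q$
whose counter is largest. It is a clique, so by Lemma~\ref{lem:progress} its colours
point to another row. Some member $Q'$ in that row makes $Q\cup Q'$ a clique. By the
same lemma $Q'$ has a larger counter, a contradiction.
\end{proof}

Let $y(x)$ be the table that holds in each cell the colour of the vertex of $x$ in that
cell. The \emph{clash problem} is to find, given $(x,y)\in\X\times\Y$, two cells that
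clash in $y(x)$. Any edge of $K_x$ that is missing from $G_y$ provides a solution.

\section{Upper Bound}\label{sec:ub}

\begin{proof}[Proof of Theorem~\ref{thm:ub}]
Start with the family $\Q_0$ of all $M=nm^k$ tuples, and repeatedly delete the tuples
that violate closure. That is, for $Q$ in row $i$, compute
\[
[Q\in\Q_{t+1}]=[Q\in\Q_t]\wedge\bigwedge_{s\ne i}\ \bigvee_{Q'\text{ in row }s}
\bigl([Q'\in\Q_t]\wedge[Q\cup Q'\text{ is a clique}]\bigr).
\]
No member of a closed family is ever deleted. The sequence is stable after $M$ rounds,
so $\Q_M$ is closed. Hence $f=\bigvee_Q[Q\in\Q_M]$. Each clique test is a conjunction
of $O(k^2)$ inputs, so this monotone circuit has size $O(k^2M^3)=n^{O(k)}$.
\end{proof}

\section{Lower Bound}\label{sec:lb}

We prove Theorem~\ref{thm:lb} for the following standard model~\cite{HP,GGKS}. The
example to keep in mind is a monotone circuit for $f$, where $a_g(x)$ and $b_g(y)$ are
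the values of gate $g$ on $K_x$ and on $G_y$.

\begin{definition}[Protocol]
A \emph{protocol} for the clash problem is a rooted dag in which each node $g$ has at
most two children and carries functions $a_g\colon\X\to\mathbb R$ and
$b_g\colon\Y\to\mathbb R$. A pair $(x,y)$ is \emph{active} at $g$ if $a_g(x)>b_g(y)$.
We require:
\begin{enumerate}[label=(P\arabic*),leftmargin=3em,noitemsep]
\item\label{p1} Every pair is active at the root.
\item\label{p2} A pair active at a non-leaf is active at one of its children.
\item\label{p3} Each leaf names two cells, which clash in $y(x)$ whenever $(x,y)$ is
active there.
\end{enumerate}
\end{definition}

\subsection{The adversary}

For $0\le c\le n^k-2$ and $s\in[n]$, let $\row(c,s)$ be the row with counter $c$ in
which every cell has pointer $s$ and marks the first digit where $c$ and $c+1$ differ.

\begin{definition}[Safe table]
A table is \emph{$t$-safe on $R\subseteq[n]$} if each row $i\in R$ equals
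$\row(c_i,s_i)$ with $c_i<t$, the pointers $s_i$ for $i\in R$ are distinct, and
\begin{equation}\label{eq:safe}
c_{s_i}=c_i+1\qquad\text{whenever $i\in R$ and $s_i\in R$.}
\end{equation}
\end{definition}

Such a table has no clash within the rows $R$. Indeed, \eqref{eq:safe} forces
$s_i\ne i$, which gives \ref{a1}, and the choice of marks gives \ref{a2}. The table is
also $t$-safe on every subset of $R$.

\begin{lemma}[Extension Lemma]\label{lem:extend}
Let the table $z$ be $t$-safe on $R$, where $0\le t\le n^k-2$, and let $R'\supseteq R$
have at most $n/2$ rows. Then some table $z'$ agrees with $z$ on the rows $R$ and is
$(t+1)$-safe on $R'$.
\end{lemma}
\begin{proof}
Rewrite each row $i\in R'\setminus R$ as $\row(c_i,s_i)$, as follows. If some row of
$R$ points to $i$, then that row is unique, and we let $c_i$ be its counter plus $1$.
Otherwise let $c_i=0$. In both cases $c_i\le t$. Choose the new pointers to be distinct
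and to avoid both $R'$ and the pointers of the rows in $R$. This is possible because
$n-|R'|-|R|\ge|R'\setminus R|$. Now \eqref{eq:safe} holds on $R'$: the old pointers
satisfy it by construction, and the new pointers leave $R'$.
\end{proof}

\subsection{Pieces}\label{sec:pieces}

To play this adversary against a protocol, we will keep $y$ fixed and rewrite rows of
$y(x)$ by changing $x$. The next definition describes sets of transversals that allow
this.

\begin{definition}[Piece]
Let $P\subseteq\X$ be nonempty and let $R\subseteq[n]$. A colouring $y$ \emph{fills}
$(P,R)$ if, for every $x\in P$, every table that agrees with $y(x)$ on the rows $R$
equals $y(x')$ for some $x'\in P$. We call $(P,R)$ a \emph{piece} if $|R|\le n/6$ and a
uniformly random $y$ fails to fill it with probability at most
$|\Sigma|^{nk}2^{-n^3}$.
\end{definition}

\begin{lemma}[Piece Lemma]\label{lem:piece}
If $X\subseteq\X$ and $|X|\ge4^{-n}|\X|$, then there is a piece $(P,R)$ with
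$P\subseteq X$.
\end{lemma}
\begin{proof}
Write $X_A=\{x\in X:A\subseteq x\}$. Choose $A\subseteq V$ maximising $n^{9|A|}|X_A|$.
Let $P=X_A$, and let $R$ be the set of rows that $A$ meets. Comparing $A$ with
$\emptyset$ shows that $P$ is nonempty and that
\[
4^{-n}m^{nk}\le n^{9|A|}|P|\le n^{9|A|}m^{nk-|A|}=n^{-|A|}m^{nk}.
\]
Thus $|R|\le|A|\le2n/\log n\le n/6$. Comparing $A$ with $A\cup B$ shows that
\begin{equation}\label{eq:spread}
\Pr_{x'\in P}[B\subseteq x']\le n^{-9|B|}\qquad\text{for all }B\subseteq V\setminus A.
\end{equation}

Call $W\subseteq V$ \emph{good} if it contains $x\setminus A$ for some $x\in P$. Let
$W$ include each vertex independently with probability $n^{-6}$, and let $Z$ be the
number of such $x$. For independent uniform $x,x'\in P$, \eqref{eq:spread} gives
\[
\frac{\E[Z^2]}{\E[Z]^2}
=\E_{x,x'}\bigl[n^{6|(x\cap x')\setminus A|}\bigr]
\le\E_x\sum_{B\subseteq x\setminus A}n^{6|B|}\,n^{-9|B|}
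\le(1+n^{-3})^{nk}\le2 .
\]
By Cauchy--Schwarz, $W$ is good with probability at least $\E[Z]^2/\E[Z^2]\ge1/2$. So
the union of $n^3$ independent copies of $W$ is good except with probability at most
$2^{-n^3}$. This union includes each vertex independently with probability at most
$n^{-3}$.

Now let $y$ be random. For a table $z$, let $W_z$ be the set of vertices whose colour
is the symbol that $z$ holds in their cell. It includes each vertex independently with
probability $1/|\Sigma|\ge n^{-3}$. Supersets of good sets are good, so $W_z$ too is
good except with probability at most $2^{-n^3}$. Hence all the sets $W_z$ are good
except with probability at most $|\Sigma|^{nk}2^{-n^3}$.

In that event $y$ fills $(P,R)$. To see this, let $x\in P$, let $z$ agree with $y(x)$
on the rows $R$, and take $x'\in P$ with $x'\setminus A\subseteq W_z$. Then $y(x')$
agrees with $z$ on the cells that miss $A$. On the cells that meet $A$ it agrees with
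$y(x)$, and hence again with $z$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lb}}\label{sec:walk}

Suppose a protocol has fewer than $2^n$ nodes and depth less than $n^k-2$. We attach
pieces to its nodes, choose one colouring that fills them all, and let the adversary
walk from the root to a leaf.

\paragraph{Attaching pieces.}
Process the nodes one at a time, children before parents. At each node $g$, every
remaining transversal $x$ either receives a piece $(P_g(x),R_g(x))$ or is discarded for
good. Let $\X_g$ be the set of transversals not discarded before $g$. For $x\in\X_g$
define a set of at most $n/3$ rows by
\[
J_g(x)=\begin{cases}
\text{the rows of the two cells named by $g$}&\text{if $g$ is a leaf,}\\
\bigcup_{h\text{ child of }g}R_h(x)&\text{otherwise.}
\end{cases}
\]
Give $x$ any piece $(P,R)$ such that $x\in P\subseteq\X_g$ and
\begin{equation}\label{eq:attach}
J_g(x')=J_g(x)\quad\text{and}\quad a_g(x')\ge a_g(x)\qquad\text{for all }x'\in P.
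\end{equation}
If there is no such piece, discard $x$.

Fewer than $2^{-n}|\X|$ transversals are discarded at $g$. Otherwise at least
$4^{-n}|\X|$ of them would share the same set $J_g(x)\subseteq[n]$, and the Piece Lemma
would find a piece among these. Its member with the least value of $a_g$ would satisfy
\eqref{eq:attach}, and so would not have been discarded. As there are fewer than $2^n$
nodes, some transversal $x_0$ is never discarded.

\paragraph{Choosing the colouring.}
Every table is $0$-safe on $\emptyset$, so the Extension Lemma gives a table $z_0$ that
is $1$-safe on $R_{\mathrm{root}}(x_0)$. A random $y$ satisfies $y(x_0)=z_0$ with
probability $|\Sigma|^{-nk}$. We attached at most $2^nm^{nk}$ pieces, so $y$ fails to
fill one of them with probability at most
\[
2^n m^{nk}\,|\Sigma|^{nk}\,2^{-n^3}<|\Sigma|^{-nk}.
\]
Here we used $m|\Sigma|^2\le n^{16}$ and $n+16n^2\log n<n^3$. We may therefore fix a
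$y$ that fills every attached piece and has $y(x_0)=z_0$.

\paragraph{Walking to a leaf.}
At the $t$-th node $g$ of the walk we hold a transversal $x$ that received a piece at
$g$, such that
\[
\text{$(x,y)$ is active at $g$}\qquad\text{and}\qquad
\text{$y(x)$ is $t$-safe on $R_g(x)$.}
\]
By \ref{p1}, we can start at the root with $t=1$ and $x=x_0$. The depth bound ensures
that $t\le n^k-2$ throughout.

To take a step, let $R'=R_g(x)\cup J_g(x)$, so that $|R'|\le n/6+n/3=n/2$. The
Extension Lemma gives a table that agrees with $y(x)$ on $R_g(x)$ and is $(t+1)$-safe
on $R'$. Since $y$ fills the piece of $x$, this table equals $y(x')$ for some
$x'\in P_g(x)$. By \eqref{eq:attach}, the pair $(x',y)$ is active at $g$, and
$J_g(x')=J_g(x)\subseteq R'$.
\begin{itemize}[label=$-$]
\item If $g$ is not a leaf, then by \ref{p2} the pair $(x',y)$ is active at a child
$h$. As $x'\in\X_g$, it received a piece at $h$, and
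$R_h(x')\subseteq J_g(x')\subseteq R'$. So $y(x')$ is $(t+1)$-safe on $R_h(x')$, and we
move to $h$ holding $x'$.
\item If $g$ is a leaf, then by \ref{p3} the table $y(x')$ has a clash within the rows
$J_g(x')\subseteq R'$. This is impossible, since it is safe on $R'$.
\end{itemize}
The walk must reach a leaf, so we have a contradiction.\qed

\section{Proofs of Theorems~\ref{thm:circuit} and~\ref{thm:proof}}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:circuit}]
The function $f$ has at most $\binom{|V|}{2}\le n^{24}/2$ inputs, and (i) is
Theorem~\ref{thm:ub}. For~(ii), take a monotone circuit for $f$, rooted at its output.
Let $a_g(x)$ and $b_g(y)$ be the values of $g$ on $K_x$ and $G_y$.
Lemma~\ref{lem:separate} gives \ref{p1}, and monotonicity of the gates gives \ref{p2}.
The input for an edge $uv$ names the cells of $u$ and $v$. A pair is active there only
if $uv$ is in $K_x$ but not in $G_y$, which gives \ref{p3}. No pair is active at a
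constant, so constants may name any cells. Now apply Theorem~\ref{thm:lb}.
\end{proof}

For resolution we use the standard game characterisation of width~\cite{Pud00,AD}. A
prover repeatedly asks an adversary for the value of a variable, or forgets a value,
and wins once the remembered values falsify a clause. If the prover can force a win on
an $N$-variate CNF while remembering at most $w$ values, then the CNF has a refutation
of width at most $w$, and hence one of size $N^{O(w)}$.

\begin{proof}[Proof of Theorem~\ref{thm:proof}]
We use a clique--colouring formula in the style of~\cite{Kra,Pud97}. Its variables are
$\alpha_v$ (``$v$ is chosen''), $\beta_{v,\sigma}$ (``$v$ has colour $\sigma$''), and
$e_{uv}$ for $u,v$ in different cells. Its clauses are:
\begin{enumerate}[label=(F\arabic*),leftmargin=3em,itemsep=0pt]
\item\label{f1} $\bigvee_v\alpha_v$ over the vertices of a cell, for each cell;
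\item\label{f2} $\bigvee_{\sigma\in\Sigma}\beta_{v,\sigma}$, for each vertex $v$;
\item\label{f3} $\neg\alpha_u\vee\neg\alpha_v\vee e_{uv}$, for $u,v$ in different cells;
\item\label{f4} $\neg e_{uv}\vee\neg\beta_{u,\sigma}\vee\neg\beta_{v,\tau}$, whenever
the cells of $u$ and $v$ clash when holding $\sigma$ and $\tau$.
\end{enumerate}
To obtain the $3$-CNF $F$, replace each clause $\ell_1\vee\dots\vee\ell_r$ of
\ref{f1}--\ref{f2} by the chain of clauses $\gamma_0$,
$(\neg\gamma_{i-1}\vee\ell_i\vee\gamma_i)_{i\in[r]}$, $\neg\gamma_r$, with fresh
variables $\gamma_i$. There are at most $n^{24}/2+6n^{15}\le n^{24}$ variables.

\emph{Upper bound.} By scanning a chain with constant memory, the prover either wins or
finds a true literal $\ell_i$. The prover can thus \emph{read} a cell, that is, find
and remember a vertex $v$ of the cell and a symbol $\sigma$ with
$\alpha_v=\beta_{v,\sigma}=1$. If two remembered cells clash, then querying the
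corresponding $e_{uv}$ falsifies \ref{f3} or \ref{f4}. The prover reads row~1, reads
the row it points to, forgets the older row, and continues in this way. By
Lemma~\ref{lem:progress} the counter increases until a clash appears, so the prover
wins. The memory used is $4k+O(1)$, which proves~(i').

\emph{Lower bound.} A transversal $x$ assigns the variables $\alpha$ and $e$ so as to
describe $x$ and $K_x$, and assigns the fresh variables of \ref{f1} so as to satisfy
their chains. A colouring $y$ does the same for $\beta$ and the fresh variables of
\ref{f2}. Consider a clause $g$ of a refutation. Let $a_g(x)=1$ if all literals of $g$
assigned by $x$ are false, and $a_g(x)=0$ otherwise. Let $b_g(y)=0$ if all literals of
$g$ assigned by $y$ are false, and $b_g(y)=1$ otherwise.

Then $(x,y)$ is active at $g$ exactly when it falsifies $g$. The empty clause
satisfies \ref{p1}, and soundness gives \ref{p2}. The only clauses of $F$ that $(x,y)$
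can falsify are those of \ref{f4}. If it falsifies one, then $u,v\in x$ and their cells
clash in $y(x)$, which gives \ref{p3}. Theorem~\ref{thm:lb} now proves~(ii').
\end{proof}

\paragraph{Stronger models.}
The proof of~(ii) applies unchanged to monotone real circuits. The proof of~(ii')
applies to semantic cutting planes with at most two premises per step. Indeed, an
inequality splits as $\lambda(x)+\mu(y)\ge\theta$, and it is falsified exactly when
$\theta-\lambda(x)>\mu(y)$. Finally, a circuit of unbounded fanin with size
$S<2^{n/2}$ and depth $D$ converts to fanin $2$ with size at most $S^2$ and depth at
most $nD$. So such a circuit for $f$ has $D\ge(n^k-2)/n$.

\begin{thebibliography}{99}
\small\setlength{\itemsep}{0pt}

\bibitem{ALWZ} R.~Alweiss, S.~Lovett, K.~Wu, and J.~Zhang.
Improved bounds for the sunflower lemma. \emph{Annals of Mathematics}, 2021.

\bibitem{AD} A.~Atserias and V.~Dalmau.
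A combinatorial characterization of resolution width. \emph{J.~Comput.\ Syst.\ Sci.}, 2008.

\bibitem{BBI} P.~Beame, C.~Beck, and R.~Impagliazzo.
Time-space trade-offs in resolution: Superpolynomial lower bounds for superlinear space.
\emph{SIAM J.~Comput.}, 2016.

\bibitem{Ber12} C.~Berkholz.
On the complexity of finding narrow proofs. \emph{FOCS}, 2012.

\bibitem{Ber14} C.~Berkholz.
The propagation depth of local consistency. \emph{CP}, 2014.

\bibitem{BG} M.~L.~Bonet and N.~Galesi.
Optimality of size-width tradeoffs for resolution. \emph{Computational Complexity}, 2001.

\bibitem{BT} S.~Buss and N.~Thapen.
A simple supercritical tradeoff between size and height in resolution.
\emph{Inf.\ Process.\ Lett.}, 2026.

\bibitem{CLNS} R.~Curticapean, M.~Liu, D.~Neuen, and T.~Seppelt.
Lower bounds for the Weisfeiler--Leman algorithm via implicit parity systems.
arXiv:2612.37711, 2026.

\bibitem{dRFJNP} S.~F.~de Rezende, N.~Fleming, D.~A.~Janett, J.~Nordström, and S.~Pang.
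Truly supercritical trade-offs for resolution, cutting planes, monotone circuits, and
Weisfeiler--Leman. arXiv:2411.14267, 2024.

\bibitem{dRV} S.~F.~de Rezende and M.~Vinyals.
Lifting with colourful sunflowers. \emph{CCC}, 2025.

\bibitem{FGI} N.~Fleming, M.~Göös, R.~Impagliazzo, T.~Pitassi, R.~Robere, L.-Y.~Tan, and
A.~Wigderson. On the power and limitations of branch and cut. \emph{CCC}, 2021.

\bibitem{FPR} N.~Fleming, T.~Pitassi, and R.~Robere.
Extremely deep proofs. \emph{ITCS}, 2022.

\bibitem{GGKS} A.~Garg, M.~Göös, P.~Kamath, and D.~Sokolov.
Monotone circuit lower bounds from resolution. \emph{Theory of Computing}, 2020.

\bibitem{GMRS} M.~Göös, G.~Maystre, K.~Risse, and D.~Sokolov.
Supercritical tradeoffs for monotone circuits. arXiv:2411.14268, 2024.

\bibitem{HP} P.~Hrubeš and P.~Pudlák.
A note on monotone real circuits. \emph{Inf.\ Process.\ Lett.}, 2018.

\bibitem{JPY} D.~S.~Johnson, C.~H.~Papadimitriou, and M.~Yannakakis.
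How easy is local search? \emph{J.~Comput.\ Syst.\ Sci.}, 1988.

\bibitem{Kra} J.~Krajíček.
Interpolation theorems, lower bounds for proof systems, and independence results for
bounded arithmetic. \emph{J.~Symb.\ Logic}, 1997.

\bibitem{LMMPZ} S.~Lovett, R.~Meka, I.~Mertz, T.~Pitassi, and J.~Zhang.
Lifting with sunflowers. \emph{ITCS}, 2022.

\bibitem{Pud97} P.~Pudlák.
Lower bounds for resolution and cutting plane proofs and monotone computations.
\emph{J.~Symb.\ Logic}, 1997.

\bibitem{Pud00} P.~Pudlák.
Proofs as games. \emph{Amer.\ Math.\ Monthly}, 2000.

\bibitem{Raz85} A.~A.~Razborov.
Lower bounds on the monotone complexity of some Boolean functions.
\emph{Dokl.\ Akad.\ Nauk SSSR}, 1985.

\bibitem{Raz16} A.~A.~Razborov.
A new kind of tradeoffs in propositional proof complexity. \emph{J.~ACM}, 2016.

\bibitem{Ros} B.~Rossman.
The monotone complexity of $k$-clique on random graphs. \emph{SIAM J.~Comput.}, 2014.

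\end{thebibliography}
\end{document}
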